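\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Zz}{{\mathcal Z}}

\begin{document}

\title[Finite and infinite projections for topological $k$-graphs]{A simple topological higher-rank graph $C^*$-algebra with a finite and an infinite projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the stably finite/purely infinite dichotomy fails for the simple $C^*$-algebras of topological higher-rank graphs, in every rank $k\ge2$. Our examples are proper and have no sources. They come from commuting local homeomorphisms, and their boundary-path groupoids are minimal, principal and amenable. No twist is used: the obstruction is a mod~$2$ Euler class of a permutation bundle.
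\end{abstract}

\maketitle

\section{Introduction}

Yeend's topological higher-rank graphs \cite{Y} bring graph algebras, higher-rank graph algebras and crossed products by $\ZZ^k$ into one groupoid framework. A simple graph algebra is either AF or purely infinite \cite{KPR}, and it is a basic question whether the simple algebras in the larger class are still either stably finite or purely infinite. In this article we show that they are not.

There has been considerable evidence in the other direction. The dichotomy holds for row-finite locally convex $k$-graphs with finitely many vertices \cite{ES}, and for surjective local homeomorphisms of finite-dimensional compact spaces \cite{CT,GHK}. Sufficient conditions for pure infiniteness are known for topological graphs \cite{Kat} and topological $k$-graphs \cite{RSWY}. For \'etale groupoids the dichotomy has been proved under regularity assumptions on a type semigroup \cite{RS,BL,KMP,ACHMT}. Elek and Tim\'ar \cite{ET} recently proved it for all minimal principal amenable ample groupoids on the Cantor set.

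The dichotomy does fail for simple nuclear $C^*$-algebras in general, by a theorem of R{\o}rdam \cite{R1} that builds on work of Villadsen \cite{V}. Keuppens and Mart\'inez \cite{KM} have given R{\o}rdam's algebra a \emph{twisted} groupoid model. R{\o}rdam's construction makes the algebra simple by adding point evaluations, and it renders these harmless by tensoring them with nontrivial line bundles. A topological $k$-graph supplies only the bundles of functions on finite covering spaces. These are flat, and each has a trivial summand, so a different mechanism is needed.

We start from a rooted tree whose nodes carry finite sets of binary coordinates, called bits, which are created and erased along the edges. The tree determines a layered graph $\Gamma$ in which every vertex has many more upper neighbours than lower ones. We attach an orthonormal family of vectors to each component of each horizontal slab of $\Gamma$. The limits of these labelled graphs form the unit space of a principal groupoid $G$, and the two operations of extending a slab upwards and downwards define a topological $2$-graph. The imbalance of degrees rules out traces on $C^*(G)$.

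We then prove that the unit of $C^*(G)$ is finite. A $2$-group acts on $\Gamma$ by flipping bits, and acts freely on a product of spheres. We construct an equivariant family of labellings over the zero set of a section of a vector bundle, and show that a top Stiefel--Whitney class survives on this zero set. The use of Euler classes to obstruct comparison of projections is due to Villadsen and R{\o}rdam.

The main difficulty is to reconcile this with minimality. As in the construction of Toeplitz-type minimal systems (see \cite{LW}), we insert rigid copies of every pattern with bounded gaps. A rigid copy multiplies the ranks of the bundles that have to be controlled, and the labels have only bounded dimension with which to pay for this. We therefore put each copy at the end of a long path along which the number of bits falls. A potential function shows that the resulting costs are summable, uniformly in the size of the pattern.

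Our labels lie in Stiefel manifolds of unbounded dimension. We make no claim about rank one, or about discrete $k$-graphs.

\section{Topological higher-rank graphs}\label{sec:graphs}

Let $T_1,\dots,T_k$ be commuting local homeomorphisms of a second-countable locally compact Hausdorff space $Y$, and write $T^p=T_1^{p_1}\cdots T_k^{p_k}$. As in \cite[Examples~2.5]{Y}, there is a topological $k$-graph $\Lambda(Y,T)$ with paths $\NN^k\times Y$, where $r(p,y)=y$, $s(p,y)=T^py$ and $d(p,y)=p$. It is proper and has no sources, and each vertex is the range of exactly one infinite path. Its boundary-path groupoid is therefore the Deaconu--Renault groupoid
\[
\{(y,p-q,y') : y,y'\in Y,\ p,q\in\NN^k,\ T^py=T^qy'\},
\]
which is amenable by \cite[Theorem~6.8]{Y}. The Cuntz--Krieger algebra of a topological $k$-graph $\Lambda$ is the $C^*$-algebra of its boundary-path groupoid $\Gg_\Lambda$.

\begin{theorem}\label{thm:main}
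For every $k\ge2$ there is a proper topological $k$-graph $\Lambda$ without sources such that $\Gg_\Lambda$ is minimal and principal, and
\[
C^*(\Gg_\Lambda)\cong \mathfrak A\otimes\Kk .
\]
Here $\mathfrak A$ is a unital simple separable nuclear $C^*$-algebra satisfying the UCT, the unit of $\mathfrak A$ is finite, and the unit of some matrix algebra over $\mathfrak A$ is infinite. In particular, $C^*(\Gg_\Lambda)$ is simple and is neither stably finite nor purely infinite.
\end{theorem}

The proof occupies the rest of the article.

\section{A tree of bits}\label{sec:tree}

We construct a rooted tree $\Tt$, growing upwards, in which each node has one or two children. We write $|u|$ for the depth of a node $u$, and $u\le v$ if $u$ lies on the path from the root to $v$.

Each node $u$ carries a finite totally ordered set $A(u)$ of \emph{bits}. Along an edge some bits are \emph{erased} and some entirely new bits are \emph{created}. The surviving bits keep their order. When a bit $x$ is created it receives a \emph{control set} $K_x$ of lower bits. A set of bits is \emph{closed} if it contains $K_x$ whenever it contains $x$.

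\begin{notation}
Each $A(u)$ comes with a partition
\[
A(u)=P(u)\sqcup O(u)\sqcup L_1\sqcup\dots\sqcup L_r .
\]
The bits in $P(u)$ are \emph{passive}, those in $O(u)$ are \emph{private}, and $L_1,\dots,L_r$ are lists, possibly empty. The concatenation $L_rL_{r-1}\cdots L_1$, read from the front, is the \emph{queue}. The order of the queue is unrelated to the total order on $A(u)$. Each list $L_i$ was \emph{opened} at a node $o_i\le u$, and $o_1\le\dots\le o_r$. We put
\[
\nu(u)=|A(u)\setminus P(u)|,\qquad
\sigma_i(u)=\sum_{o_i\le w\le u}2^{\nu(w)},\qquad
\delta_i(u)=\log_2\sigma_i(u)-\nu(u).
\]
Thus $\delta_i(u)\ge0$. At the root there are no bits, and there is one empty list, opened there.
\end{notation}

\begin{dfn}\label{dfn:step}
An \emph{ordinary step} from $u$ to a child $v$ consists of the following operations.
\begin{enumerate}
\item Let $i$ be least with $\delta_i(u)\le350$. Replace $L_i$ by $L_r\cdots L_i$, keeping $o_i$, and discard the lists of higher index.
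\item Erase the first $150$ bits of $L_i$, or all of them if there are fewer.
\item Create $500$ \emph{ordinary} bits, above all other bits, with control set $P(u)\cup L_1\cup\dots\cup L_{i-1}$. Append them to the back of $L_i$ in increasing order.
\end{enumerate}
\end{dfn}

Since $\nu(v)\ge\nu(u)+350$, we have $2^{\delta_j(v)}\le2^{\delta_j(u)-350}+1$ for $j\le i$. Hence
\begin{equation}\label{eq:delta}
\delta_i(v)\le1,\qquad\text{and}\qquad \delta_j(v)\le\delta_j(u)-349\quad\text{for }j<i .
\end{equation}
We take an ordinary step only after another ordinary step or just after opening a list. So $\delta_r(u)\le1$, and the index $i$ exists.

The next definition uses finite rooted trees $\Zz_m$ carrying bits, and positive integers $n_m$. These are chosen below.

\begin{dfn}\label{dfn:excursion}
An \emph{excursion of level $m$} from a node $s$ with $O(s)=\emptyset$ consists of a path $s=a_0,a_1,\dots,a_n=b_0,b_1,\dots,b_n$, where $n=n_m$, with the following structure.
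\begin{enumerate}
\item Each edge $a_{j-1}\to a_j$ is an ordinary step which also creates ten private \emph{reserve} bits. They have control set $P(s)$. They lie above $P(s)\cup O(a_{j-1})$ and below all other bits.
\item Each edge $b_{j-1}\to b_j$ erases the ten highest reserve bits in $O(b_{j-1})$ and creates two private \emph{auxiliary} bits. They have control set $P(s)$. They lie above $P(s)$ and the earlier auxiliary bits in $O(b_{j-1})$, and below all other bits. The lists do not change.
\item For $1\le j\le n$, each of $a_j$ and $b_j$ has a \emph{plain} child, obtained by releasing the private bits and then taking an ordinary step. At $a_j$, the private bits are put at the front of $L_r$, in decreasing order. At $b_j$, they form a new list $L_{r+1}$, in decreasing order, opened at $b_j$.
\item The other child of $b_n$ is the root of a copy of $\Zz_m$, called a \emph{block of level $m$}. At a node $z$ of the block, $A(z)$ consists of $A(b_n)$ and a new copy of the set of bits at the corresponding node of $\Zz_m$. The copied bits are \emph{inert}. They have empty control sets, and lie above $P(s)\cup O(b_n)$ and below the queue. The lists do not change, $O(z)=\emptyset$, and $P(z)$ consists of all bits outside the queue.
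\item Each leaf of the block has a single plain child, obtained by opening a new empty list at that leaf and then taking an ordinary step.
\end{enumerate}
\end{dfn}

\begin{dfn}
The tree $\Tt$ is generated as follows. The root is plain. Every plain node $u$ has a plain child, obtained by an ordinary step. Let $m$ be the largest integer such that $m!$ divides $|u|+1$. If $|L_r|\ge10n_m$ at $u$, then an excursion of level $m$ also starts from $u$.
\end{dfn}

We choose $\Zz_m$ and $n_m$ recursively. Consider the tree generated using only excursions of level less than $m$. Start with all its nodes of depth at most $m$. Whenever the root of a block of level $m'$ has been included, include that block and all nodes at most $m'$ generations above its leaves. Call the resulting subtree $\Zz_m$.

We shall have $n_j\ge j$ for all $j$. Hence a block whose root is at most $m'$ generations above a leaf of another block has level less than $m'$, and so $\Zz_m$ is finite. Each node of $\Zz_m$ has either all or none of its children in $\Zz_m$. Let $H_m$ be the height of $\Zz_m$, and let $\beta_m$ be the largest number of bits at one of its nodes. Choose $n_m>n_{m-1}$ with
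\begin{equation}\label{eq:nm}
m!\mid n_m\qquad\text{and}\qquad n_m\ge\beta_m+2H_m+2 .
\end{equation}
No excursion of level at least $m$ can start in $\Zz_m$, because the lists there are too short. Thus $\Zz_1\subset\Zz_2\subset\cdots$ are subtrees of $\Tt$ with union $\Tt$. The root of a block of level $m$ has depth divisible by $m!$.

\begin{notation}
For an edge $e\colon u\to v$, put $B(e)=A(u)\cup A(v)$, and define $K(e)$ as follows.
\begin{itemize}
\item If $e$ is an ordinary step, $K(e)$ is the control set in Definition~\ref{dfn:step}(3).
\item If $e$ is an edge $b_{j-1}\to b_j$, then $K(e)=A(u)\setminus O(u)$.
\item If $v$ lies in a block, $K(e)=B(e)$.
\end{itemize}
\end{notation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The sets $A(u)$, $P(u)$, $K(e)$ and $K_x$ are closed.
\item $P(u)$ is an initial segment of $A(u)$ containing all its inert bits, and $|P(u)|\le2|u|$.
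\item For $e\colon u\to v$ we have $P(u)\subset K(e)$, and $K(e)$ contains no non-inert bit that is created or erased on $e$.
\item Each edge erases at most $150$ bits and creates at most $510$. Each node has an outgoing edge that creates at least $500$ bits.
\end{enumerate}
\end{lemma}

\begin{proof}
The control sets of private and passive bits consist of passive bits. A bit that controls a bit $x$ of the queue is passive or is behind $x$ in the queue, and every operation preserves this. Bits leave the queue only from the front. Passive bits are erased only inside the block that created them, where they control nothing. This gives (1).

Passing through a block of level $m$ adds at most $2n_m+\beta_m\le3n_m$ passive bits, and the block is preceded by the $2n_m$ edges of its excursion. This gives the bound in (2). The remaining statements follow from the definitions, by induction on the level in the case of blocks.
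\end{proof}

By a \emph{copy} of $\Zz_m$ we mean a block of level $m$, or the image in a block of a copy contained in the tree on which that block is modelled.

\begin{lemma}\label{lem:syndetic}
For each $m$ there is an integer $g$ such that the descendants of any node within $g$ generations include a whole copy of $\Zz_m$.
\end{lemma}

\begin{proof}
Along a path of plain children, the length of the last list grows by at least $350$ at each step. The depths allowed for level $m$ recur with period $(m+1)!$. So some integer $g_0$ works for all nodes outside the blocks.

A node $u$ of a block lies in a chain $Z_1\subset\dots\subset Z_j$ of copies of levels $m_1<\dots<m_j$, where $Z_j$ is the block and $u$ corresponds to a node of $\Zz_{m_1}$ outside the blocks. If $Z_1$ contains all descendants of $u$ within $g_0$ generations, then these include a copy of $\Zz_m$. Otherwise, move at most $g_0$ generations up to a child $u'$ of a leaf of $Z_1$. Either $u'$ is outside the blocks, or its chain is $Z_2\subset\dots\subset Z_j$. In the second case, if $m_1>g_0$, then $Z_2$ contains all descendants of $u'$ within $g_0$ generations, by the definition of $\Zz_{m_2}$. The levels increase strictly, so we succeed after at most $g_0+1$ moves.
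\end{proof}

\section{Dimension estimates}\label{sec:dim}

In this section we assign a dimension $N_x$ to each bit. It will be large enough to support an Euler class, and small enough to allow labels of bounded dimension. The letter $C$ denotes an absolute constant, which may change from line to line.

\begin{dfn}
For $x\in A(u)\setminus P(u)$, let $\ell_x(u)$ be the number of bits of $A(u)\setminus K_x$ below $x$. If $x\in L_i$, let $h_x(u)$ be the number of bits that are ahead of $x$ in the queue and above $x$ in the order, and put
\[
\Phi^0_x(u)=\ell_x(u)+\tfrac1{10}h_x(u)+\tfrac15\delta_i(u).
\]
For $x$ in the queue, define
\[
\Phi_x(u)=\begin{cases}
\Phi_x^0(u)&\text{if $u$ is plain or $u=a_j$,}\\
\Phi_x^0(u)+2j&\text{if $u=b_j$,}\\
\Phi_x(b_n)-2(j+1)&\text{if $u$ has height $j$ in the block following $b_n$.}
\end{cases}
\]
For $x\in O(u)$, define $\Phi_x(u)=\ell_x(u)+\frac1{10}|\{y\in O(u):y>x\}|+\frac15$.
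\end{dfn}

\begin{lemma}\label{lem:potential}
We always have $\ell_x(u)\le\Phi_x(u)$. If $v$ is a child of $u$, $x\in A(u)$, and $x$ is in the queue at $v$, then $\Phi_x(v)\le\Phi_x(u)-2$.
\end{lemma}

\begin{proof}
Let $z$ be a node of a block of level $m$, and write $n=n_m$. Then $\nu(z)=\nu(b_n)-2n$, so $\delta_i(z)\le\delta_i(b_n)+2n+H_m+1$. Also $\ell_x(z)\le\ell_x(b_n)+\beta_m$ and $h_x(z)=h_x(b_n)$. By \eqref{eq:nm},
\[
\Phi^0_x(z)\le\Phi_x(b_n)-2n+\beta_m+\tfrac15(2n+H_m+1)\le\Phi_x(b_n)-2(H_m+1)\le\Phi_x(z).
\]
So $\Phi_x^0\le\Phi_x$ for every bit in the queue, and the first assertion follows. The second holds by definition when $v$ lies in a block.

On an edge $b_{j-1}\to b_j$, the number $\ell_x$ falls by $8$, $h_x$ is unchanged, and $\delta_i$ rises by at most $9$. So $\Phi_x$ changes by at most $-8+\frac95+2<-2$.

Releasing private bits, or opening an empty list, does not change $\Phi_x^0$ for bits already in the queue, since the released bits are lower. A released bit enters a list with $\delta\le1$, so its value of $\Phi^0_x$ is at most $\Phi_x(u)$. It remains to show that an ordinary step lowers $\Phi^0_x$ by at least $2$. Let $i$ be as in Definition~\ref{dfn:step}. The creation of reserve bits, if there is any, raises $\ell_x$ by $10$.

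Suppose that $x$ is in the merged list $L_i$. Since $x$ survives, $150$ bits ahead of it are erased. None of them belongs to $K_x$, so each lowers $\ell_x$ or $h_x$ by one. The new ordinary bits are behind $x$ and above $x$. By \eqref{eq:delta}, the change in $\Phi_x^0$ is at most $10-15+\frac15<-2$.

Suppose that $x\in L_j$ with $j<i$. Then $h_x$ rises by at most $500$. By \eqref{eq:delta}, the change is at most $10+50-\frac{349}5<-2$.
\end{proof}

\begin{dfn}\label{dfn:N}
Put $N_x=0$ if $x$ is inert. Otherwise put
\[
N_x=\Big\lceil\,3\sum_{u\,:\,x\in A(u)\setminus P(u)}2^{\Phi_x(u)}\Big\rceil .
\]
\end{dfn}

\begin{lemma}\label{lem:N}
If $x$ is an ordinary bit created on an edge ending at $w$, then $N_x\le C2^{|A(w)\setminus K_x|}$. For an excursion with $n=n_m$ and for $0\le d\le n$,
\begin{equation}\label{eq:private}
\sum_{x\in O(b_d)}N_x\le C2^{|O(b_d)|}.
\end{equation}
The sum of $N_x$ over all reserve and auxiliary bits of the excursion is at most $C2^{10n}$.
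\end{lemma}

\begin{proof}
A bit in the queue stays there until it is erased, and nodes have at most two children. So by Lemma~\ref{lem:potential}, if $x$ is in the queue at $u$, the nodes $v\ge u$ contribute at most $2\cdot2^{\Phi_x(u)}$ to the sum in Definition~\ref{dfn:N}. For an ordinary bit we have $h_x(w)=0$ and $\delta_i(w)\le1$, which gives the first assertion.

For a reserve or auxiliary bit, the same observation reduces the sum, up to a constant factor, to the nodes at which the bit is private. A reserve bit created on $a_{j-1}\to a_j$ is private at $a_i$ for $j\le i\le n$, and at $b_d$ for $d\le n-j$. There
\[
\Phi_x(a_i)\le9j+i+2,\qquad \Phi_x(b_d)\le9j+n+d+2 .
\]
Summing geometric series gives $N_x\le C2^{8j+2n}$. An auxiliary bit created on $b_{j-1}\to b_j$ is private at $b_d$ for $j\le d\le n$, and there $\Phi_x(b_d)\le n+j-\frac45(d-j)+1$. Hence $N_x\le C2^{n+j}$.

The set $O(b_d)$ consists of the reserve bits with $j\le n-d$ and the auxiliary bits with $j\le d$. So the sum in \eqref{eq:private} is at most $C(2^{10n-8d}+2^{n+d})$, and $n+d\le10n-8d=|O(b_d)|$. The last assertion follows from the cases $d=0$ and $d=n$.
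\end{proof}

\begin{lemma}\label{lem:edge}
For every edge $e$,
\[
\sum_{x\in B(e)\setminus K(e)}N_x2^{|K_x\setminus K(e)|}\le C2^{|B(e)\setminus K(e)|}.
\]
\end{lemma}

\begin{proof}
The sum is empty if $e$ ends in a block. For an edge $b_{j-1}\to b_j$, the bound follows from \eqref{eq:private}. Let $e\colon u\to v$ be an ordinary step, with $i$ as in Definition~\ref{dfn:step}. The lists $L_1,\dots,L_{i-1}$ have not changed since $L_i$ was opened. Let $\nu_0$ be their total length. Each $x\in B(e)\setminus K(e)$ is of one of three kinds.

First, $x$ may be an ordinary bit created on an edge ending at a node $w$ with $o_i<w\le v$. Then $K_x$ contains $P(w)\cup L_1\cup\dots\cup L_{i-1}$, and so does $K(e)$. By Lemma~\ref{lem:N}, the term for $x$ is at most $C2^{\nu(w)-\nu_0}$. Each $w$ accounts for at most $500$ such bits.

Second, $x$ may be a reserve or auxiliary bit of an excursion starting at a node $s$ with $o_i\le s\le u$. Then $K_x=P(s)\subset K(e)$. The last list at $s$ has index at least $i$ and length at least $10n_m$, where $m$ is the level of the excursion. So all such bits for a given $s$ contribute at most $C2^{10n_m}\le C2^{\nu(s)-\nu_0}$.

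Third, $o_i$ may be a node $b_j$, with $x\in O(b_j)$. By \eqref{eq:private}, these bits contribute at most $C2^{\nu(o_i)-\nu_0}$.

The whole sum is therefore at most $C\sigma_i(v)2^{-\nu_0}$. By \eqref{eq:delta} this is at most $2C2^{\nu(v)-\nu_0}$, and $\nu(v)-\nu_0=|A(v)\setminus K(e)|$.
\end{proof}

\begin{notation}
For a node $u$ and $n\ge1$, the \emph{piece} $(u,n)$ is the subtree consisting of $u$ and its descendants within $n$ generations. Let $I(u,n)$ and $B(u,n)$ be the intersection and the union of the sets $A(w)$ over this piece. Let $K(u,n)$ be the intersection of $I(u,n)$ with the sets $K(e)$ for all edges $e$ of the piece. These three sets are closed, and Lemma~\ref{lem:basic} gives
\[
I(u,n)\cap P(u)\subset K(u,n),\qquad |B(u,n)\setminus I(u,n)|\le\tau_n:=660\cdot2^{n+1}.
\]
\end{notation}

\begin{prop}\label{prop:piece}
There are positive integers $C_n$ such that, for every piece $(u,n)$ with associated sets $I$, $B$ and $K$,
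\[
\sum_{x\in B\setminus K}N_x2^{|K_x\setminus K|}\le C_n2^{|I\setminus K|}.
\]
\end{prop}

\begin{proof}
Every non-inert $x\in B\setminus K$ lies in $B(e)\setminus K(e)$ for some edge $e$ of the piece. If $x\in I$, this follows from the definition of $K$. If $x\notin I$, it follows from Lemma~\ref{lem:basic}(3). Now $K\subset K(e)\subset B(e)$ and $|K_x\setminus K|\le|K_x\setminus K(e)|+|K(e)\setminus K|$. By Lemma~\ref{lem:edge}, the bits belonging to a given $e$ contribute at most $C2^{|B(e)\setminus K|}\le C2^{\tau_n}2^{|I\setminus K|}$. There are fewer than $2^{n+1}$ edges.
\end{proof}

\section{A minimal principal groupoid}\label{sec:groupoid}

Let $\Gamma$ be the graph whose vertices are the pairs $(u,\xi)$ with $u\in\Tt$ and $\xi\in\{0,1\}^{A(u)}$. There is an upward edge from $(u,\xi)$ to $(v,\xi')$ when $v$ is a child of $u$ and $\xi,\xi'$ agree on $A(u)\cap A(v)$. The \emph{height} of $(u,\xi)$ is $|u|$. Every vertex has at least $2^{500}$ upper neighbours. Every vertex of positive height has between $1$ and $2^{150}$ lower neighbours.

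The \emph{slab} $[j,j+n]$, of \emph{width} $n$, is the subgraph on the vertices with heights in that interval. For $n\ge1$ its components are the sets
\[
C(u,n,t)=\{(w,\xi): w\text{ lies in the piece }(u,n),\ \xi|_{I(u,n)}=t\},
\]
where $|u|=j$ and $t\in\{0,1\}^{I(u,n)}$. Indeed, every vertex of the slab is joined downwards to one at height $j$. A bit of $A(u)\setminus I(u,n)$ can then be changed on its own, by going up to a node where it has been erased and coming back. Each component has at most $c_n:=2^{n+1+\tau_n}$ vertices. Put $M_n=c_n+C_n$.

\begin{dfn}
A \emph{labelling} assigns to each slab component of each width $n\ge1$ an orthonormal family in $\RR^{M_n}$, indexed by the vertices of that component.
\end{dfn}

Write $\Gamma_m$ for the part of $\Gamma$ over $\Zz_m$. A labelling of $\Gamma_m$ labels those components whose pieces are contained in $\Zz_m$. The part of $\Gamma$ over a block of level $m$ is a disjoint union of copies of $\Gamma_m$, one for each element of $\{0,1\}^{A(b_n)}$.

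We now choose labellings $\lambda_m$ of $\Gamma_m$. Given these, we call a labelling \emph{admissible} if it agrees with $\lambda_m$ on every copy of $\Gamma_m$ over a block of level $m$, for all $m$. Admissibility on $\Gamma_j$ involves only $\lambda_1,\dots,\lambda_{j-1}$. Distinct components are labelled independently, so admissible partial labellings always extend. By a diagonal enumeration, we can therefore choose each $\lambda_m$ to be admissible, in such a way that
\begin{equation}\label{eq:dense}
\parbox{0.82\textwidth}{for all $j$, every admissible labelling of $\Gamma_j$ is a cluster point of the sequence of restrictions of the $\lambda_m$, $m\ge j$.}
\end{equation}
An admissible labelling agrees with $\lambda_m$ over every copy of $\Zz_m$, including the nested ones.

\begin{dfn}
Let $\gamma$ be a vertex of height $h\ge R$ in a labelled graph. The \emph{$R$-view} of $\gamma$ is the isomorphism class of the following data: the component of $[h-R,h+R]$ containing $\gamma$, pointed at $\gamma$; the labels of all slab components inside it; and the residue of $h$ modulo $R!$.
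\end{dfn}

There are only finitely many underlying graphs. Their automorphism groups act freely on the spaces of labels, because the label of the whole component distinguishes its vertices. So the possible $R$-views form a compact metrizable space $V_R$. The views with a second marked vertex form a finite covering space $V'_R$ of $V_R$.

Let $X\subset\prod_RV_R$ be the set of all limits of the views of vertices $\gamma_i$, in admissible labellings of $\Gamma$, whose heights tend to infinity. Then $X$ is nonempty, compact and metrizable. A point $\mathbf x\in X$ is the union of its views. It is thus a connected, pointed, labelled, layered graph, whose base point we put at height $0$, together with compatible residues for its heights. Moving the base point to a vertex $\gamma$ gives another point $\mathbf x^\gamma\in X$.

Let $G$ be the set of pairs $(\mathbf x,\gamma)$, where $\gamma$ is a vertex of $\mathbf x$, with source $\mathbf x$ and range $\mathbf x^\gamma$. We topologize the set of pairs with $\gamma$ in the $R$-view of $\mathbf x$ as the pullback of $V_R'\to V_R$, and declare it open. Then $G$ is a second-countable locally compact Hausdorff \'etale groupoid with unit space $X$.

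\begin{prop}\label{prop:G}
The groupoid $G$ is principal and minimal, and has no invariant probability measure.
\end{prop}

\begin{proof}
Suppose that $\mathbf x^\gamma=\mathbf x$. Then an automorphism takes the base point to $\gamma$. The residues force $\gamma$ to have height $0$. So the automorphism preserves a slab component containing both vertices. The label of that component distinguishes its vertices, so $\gamma$ is the base point. Hence $G$ is principal.

Let $U\subset V_R$ be an open set containing the $R$-view of a point of $X$. Then $U$ contains the view of a vertex $\gamma$ in some admissible labelling of $\Gamma$. By \eqref{eq:dense}, there is $m\ge R$ such that this view lies inside $\Gamma_m$ and the view $\omega$ of $\gamma$ under $\lambda_m$ belongs to $U$. Copies of $\Zz_m$ are rooted at depths divisible by $m!$. So Lemma~\ref{lem:syndetic} shows that, in every admissible labelling, each vertex is within a fixed distance of a vertex with view exactly $\omega$. This property passes to limits. Every orbit in $X$ therefore contains a point with view in $U$, and $G$ is minimal.

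An invariant probability measure would give the number of upper neighbours and the number of lower neighbours of the base point the same integral. The first is at least $2^{500}$ and the second is at most $2^{150}$.
\end{proof}

\section{The topological $k$-graph}\label{sec:kgraph}

\begin{prop}\label{prop:kgraph}
For each $k\ge2$ there is a proper topological $k$-graph $\Lambda$ without sources such that $G$ is the reduction of $\Gg_\Lambda$ to a compact open set meeting every orbit, and $C^*(\Gg_\Lambda)\cong C^*(G)\otimes\Kk$.
\end{prop}

\begin{proof}
For $n\ge0$, let $G_n$ consist of the pairs $(\mathbf x,\gamma)$ such that $\gamma$ has height $0$ and is joined to the base point within the slab $[0,n]$. This is a compact open principal subgroupoid of $G$. So $X_n=X/G_n$ is compact and metrizable, the quotient map is a local homeomorphism, and $X_0=X$. A point of $X_n$ is a labelled graph with a distinguished slab component of width $n$.

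Define $T_1,T_2\colon X_n\to X_{n+1}$ by extending the slab one layer upwards and one layer downwards respectively, and taking the component that contains the given one. The map $T_1$ is induced by the identity of $X$. The map $T_2$ is induced locally by a bisection that moves the base point to a lower neighbour. Both are therefore local homeomorphisms. They are surjective, because every vertex has an upper neighbour, and they commute.

Let $\Gg$ be the Deaconu--Renault groupoid of $T_1,T_2$ on $Y=\bigsqcup_nX_n$. By surjectivity, $X_0$ meets every orbit. For $\mathbf x\in X_0$, the point $T^p\mathbf x$ is $\mathbf x$ together with the component of $[-p_2,p_1]$ containing the base point. Hence $T^p\mathbf x=T^q\mathbf y$ holds exactly when $p_1+p_2=q_1+q_2$ and $\mathbf y=\mathbf x^\gamma$ for a vertex $\gamma$ of height $p_1-q_1$ in that component. Every vertex of $\mathbf x$ occurs in this way. Thus
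\[
(\mathbf x,\gamma)\mapsto(\mathbf x^\gamma,(-h,h),\mathbf x),\qquad h\text{ the height of }\gamma,
\]
is a bijective homomorphism $G\to\Gg|_{X_0}$. It is continuous, since $p$ and $q$ can be chosen locally constant. Both groupoids are \'etale and the map is the identity on units, so it is an isomorphism of topological groupoids.

Finally, on $Y\times\NN\times\ZZ^{k-2}$ consider the maps $(y,j,z)\mapsto(T_iy,0,z)$ for $i=1,2$, and the $k-2$ coordinate translations of $\ZZ^{k-2}$. These are $k$ commuting local homeomorphisms. Let $\Lambda$ be the associated topological $k$-graph. Then $\Gg_\Lambda$ is the product of $\Gg$ with the full equivalence relation on $\NN\times\ZZ^{k-2}$. So $C^*(\Gg_\Lambda)$ is stable and contains $C^*(G)$ as a full corner, and Brown's theorem \cite{Br} completes the proof.
\end{proof}

In particular $G$ is amenable. Put $\mathfrak A=C^*(G)$. By Proposition~\ref{prop:G}, this unital separable nuclear $C^*$-algebra is simple \cite[Theorem~5.1]{BCFS}. It satisfies the UCT by \cite{Tu}.

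\section{Finiteness of the unit}\label{sec:finite}

\begin{theorem}\label{thm:finite}
The unit of $\mathfrak A$ is finite.
\end{theorem}

For the proof we need some notation and three lemmas.

\begin{notation}
Fix an integer $D$, and consider only the nodes of depth at most $D$ and their bits. Give these bits a total order extending the order on each $A(u)$; this can be done by inserting them one edge at a time.

Let $W$ be the group of transformations of the $\{0,1\}$-valued functions on these bits of the form
\[
(g\xi)(x)=\xi(x)+g_x(\xi|_{K_x})\pmod2,
\]
where $g_x\colon\{0,1\}^{K_x}\to\{0,1\}$ is arbitrary for non-inert $x$, and $g_x=0$ for inert $x$. These form a group because each $K_x$ is closed and lies below $x$. The group $W$ acts on $\{0,1\}^A$ for every closed set $A$. It therefore acts by automorphisms on the slab $[0,D]$ of $\Gamma$.

For non-inert $x$, let $S_x$ be the space of maps $\{0,1\}^{K_x\cup\{x\}}\to S^{N_x}$ that change sign when the coordinate $x$ is flipped. It is a product of $2^{|K_x|}$ spheres of dimension $N_x$. Put $S=\prod_xS_x$. Then $W$ acts on $S$ by precomposition. The action is free, as one sees by considering the lowest $x$ with $g_x\ne0$. We identify representations of $W$ with the associated vector bundles over the closed manifold $S/W$.

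For a closed set $A$, let $E(A)$ be the space of real functions on $\{0,1\}^A$. The same construction applies to the bits of $A$ alone, and shows that
\begin{equation}\label{eq:pullback}
E(A)\text{ is pulled back from a manifold of dimension }\sum_{x\in A}N_x2^{|K_x|}.
\end{equation}
For non-inert $x\in A$, let $E_x(A)\subset E(A)$ consist of the functions that depend only on the bits $y\le x$ and change sign when $x$ is flipped. If $A_0$ is an initial segment of $A$ containing its inert bits, there is an orthogonal decomposition
\[
E(A)=E(A_0)\oplus\bigoplus_{x\in A\setminus A_0}E_x(A).
\]
Define
\[
F=\bigoplus_{|u|\le D}\ \bigoplus_{x\in A(u)\setminus P(u)}E_x(A(u)),\qquad
F'=\bigoplus_{|u|+n\le D}\ \bigoplus_{x\in I(u,n)\setminus P(u)}E_x(I(u,n)).
\]
\end{notation}

\begin{lemma}\label{lem:euler}
The top Stiefel--Whitney class of $F\oplus F\oplus F'$ is nonzero on $S/W$.
\end{lemma}

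\begin{proof}
Adding the non-inert bits in increasing order exhibits $S/W$ as an iterated fibre bundle. The fibre at stage $x$ is a product of $2^{|K_x|}$ copies of $\RR P^{N_x}$. The bundle $E_x(A)$ is pulled back from stage $x$. On the fibre at that stage it is the sum of the tautological line bundles of the factors, each with multiplicity $2^{l}$, where $l$ is the number of bits of $A\setminus K_x$ below $x$.

We bound the total multiplicity for a fixed $x$. The summand $E_x(A(u))$ contributes $2^{\ell_x(u)}\le2^{\Phi_x(u)}$. For the summand $E_x(I(u,n))$, go up $n$ generations from $u$ to a node $w$, choosing the plain child whenever there is one. The bit $x$ is in the queue at every node after $u$ on this path, and $I(u,n)\subset A(w)$. By Lemma~\ref{lem:potential}, the contribution is at most $2^{\ell_x(w)}\le4^{-n}2^{\Phi_x(u)}$. So the total is at most $(2+\frac13)\sum_u2^{\Phi_x(u)}\le N_x$.

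Add copies of $E_x(K_x\cup\{x\})$ until the multiplicity is exactly $N_x$. The sum of the bundles belonging to $x$ now has rank equal to the dimension of the fibre at stage $x$. Its top class on that fibre is the generator of the top mod~$2$ cohomology group. Integrating over the fibres in turn shows that the top class of the enlarged bundle evaluates to $1$ on the fundamental class of $S/W$. The top class of $F\oplus F\oplus F'$ is a factor of it.
\end{proof}

\begin{lemma}\label{lem:labels}
There are a continuous $W$-equivariant map $\varphi\colon S\to F'$ and a continuous $W$-equivariant map from $\varphi^{-1}(0)$ to the space of admissible labellings of the slab $[0,D]$.
\end{lemma}

\begin{proof}
If a piece is contained in a block, give its components their prescribed labels, and let the corresponding summand of $\varphi$ be zero. These labels are $W$-invariant, because they depend only on inert coordinates and $W$ fixes those.

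Fix any other piece $(u,n)$, with associated sets $I$, $B$ and $K$, and put $q=2^{|I\setminus K|}$. For $t\in\{0,1\}^I$, let $\mathrm{St}(t)$ be the Stiefel manifold of orthonormal families in $\RR^{M_n}$ indexed by $C(u,n,t)$. It is $(M_n-c_n-1)$-connected. For $s\in\{0,1\}^K$, let $J_s$ be the join of the $q$ spaces $\mathrm{St}(t)$ with $t|_K=s$. By \cite[Lemma~2.3]{Mi}, $J_s$ is $(q(C_n+1)-2)$-connected, and hence $(qC_n-1)$-connected.

Form a group $W'$ and a manifold $S'$ in the same way as $W$ and $S$, using the bits $B\setminus K$, the control sets $K_x\setminus K$ and the same numbers $N_x$. Let $W_s$ be the stabilizer of $s$ in $W$. Substituting the values $s$ for the coordinates in $K$ gives a homomorphism $W_s\to W'$ and an equivariant map $S\to S'$. The action of $W_s$ on $J_s$ factors through an action of $W'$.

The group $W'$ acts freely on $S'$, and $\dim S'\le qC_n$ by Proposition~\ref{prop:piece}. So there is a $W'$-equivariant map $S'\to J_s$, constructed cell by cell, and hence a $W_s$-equivariant map $S\to J_s$. Make such a choice for one $s$ in each $W$-orbit, and translate it by $W$ to the others.

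We obtain, equivariantly, continuous weights $\mu_t\colon S\to[0,1]$ with $\sum_{t|_K=s}\mu_t=1$ for each $s$, and continuous maps $\{\mu_t>0\}\to\mathrm{St}(t)$. At each point of $S$, the function $t\mapsto\mu_t-1/q$ is orthogonal to $E(K)$, and hence to $E(I\cap P(u))$. It therefore lies in $\bigoplus_{x\in I\setminus P(u)}E_x(I)$. We take it as the summand of $\varphi$ for this piece. Where it vanishes, every $\mu_t$ is positive, so every component $C(u,n,t)$ has received a label.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose that the unit of $\mathfrak A$ is infinite, and let $p\ge1$. Then there are $R$ and $J_0$ with the following property. For $J\ge J_0$, each admissible labelling of the slab $[0,J+R]$ determines an injective linear map
\[
\bigoplus_{|u|=J}E(A(u))_\CC^{\oplus p}\longrightarrow\bigoplus_{|u|\le J+R}E(A(u))_\CC ,
\]
which depends continuously on the labelling and equivariantly under $W$.
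\end{lemma}

\begin{proof}
An infinite projection in a simple $C^*$-algebra is properly infinite \cite{Cu}. So $\mathfrak A$ contains $p$ isometries with orthogonal ranges. Approximate them by $f_1,\dots,f_p\in C_c(G)$ with $\|(f_i^*f_j)_{i,j}-1\|<1$. By the Stone--Weierstrass and Tietze theorems, we may assume that for some $R$ each $f_i(\mathbf x,\gamma)$ is zero when $\gamma$ is outside the $R$-view of $\mathbf x$, and is otherwise given by a continuous function $\hat f_i$ on $V'_R$.

Consider an $R$-view with underlying component $\Delta$ and middle layer $\Delta_0$. For $\gamma\in\Delta_0$, let $\Delta^\gamma$ be the view obtained by moving the base point to $\gamma$. Define
\[
\ell^2(\Delta_0)^{\oplus p}\to\ell^2(\Delta),\qquad
\delta_\gamma\otimes e_i\mapsto\sum_{\gamma'\in\Delta}\hat f_i(\Delta^\gamma,\gamma')\,\delta_{\gamma'} .
\]
If the view is that of a point $\mathbf x\in X$, this map is a restriction of the row $(f_1,\dots,f_p)$ in the regular representation at $\mathbf x$, and so it is injective. Injectivity is an open condition on $V_R$. By compactness and the definition of $X$, it therefore holds for the views of all vertices of height at least some $J_0\ge R$, in all admissible labellings. For $J\ge J_0$, take the direct sum of these maps over the components of the slab $[J-R,J+R]$.
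\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $u_J$ be the node of depth $J\ge1$ reached from the root through plain children. Then $|A(u_J)|\ge350J$, and the edge $e$ ending at $u_J$ has $K(e)=\emptyset$. Put $\rho=2^{|A(u_J)|}$. By Lemma~\ref{lem:edge} and \eqref{eq:pullback}, there is an absolute constant $C'$ such that $E(A(u_J))$, which has rank $\rho$, is pulled back from a manifold of dimension at most $C'\rho$. Fix an integer $p\ge C'+1$. Then $E(A(u_J))_\CC^{\oplus p}$ contains a trivial complex bundle of rank $\rho$.

Next consider $P(u)$. Its non-inert bits are the sets $O(b_n)$ belonging to the at most $|u|$ blocks that meet the path to $u$. By \eqref{eq:private}, each such set contributes at most $C2^{|P(u)|}$ to the dimension in \eqref{eq:pullback}. So $E(P(u))_\CC$ embeds in a trivial bundle of rank at most $(1+C|u|)2^{|P(u)|}$. By Lemma~\ref{lem:basic}(2), the bundle $\bigoplus_{|u|\le D}E(P(u))_\CC$ embeds in a trivial bundle of rank
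\[
t\le2^{D+1}(1+CD)4^D .
\]

Suppose that the unit of $\mathfrak A$ is infinite, and take $R$ and $J_0$ from Lemma~\ref{lem:local}. Put $D=J+R$, where $J\ge J_0$ is so large that $t<2^{350J}\le\rho$. Let $Z=\varphi^{-1}(0)/W$, with $\varphi$ as in Lemma~\ref{lem:labels}. Lemmas~\ref{lem:labels} and~\ref{lem:local} give embeddings of bundles over $Z$:
\[
\CC^{\rho}\hookrightarrow E(A(u_J))_\CC^{\oplus p}\hookrightarrow\bigoplus_{|u|\le D}E(A(u))_\CC
=F_\CC\oplus\bigoplus_{|u|\le D}E(P(u))_\CC\hookrightarrow F_\CC\oplus\CC^{t}.
\]
The composite extends to an embedding over an open neighbourhood $U$ of $Z$ in $S/W$. Since $\rho>t$, the bundle $F_\CC\cong F\oplus F$ is stably isomorphic over $U$ to a bundle of smaller rank. So its top Stiefel--Whitney class vanishes on $U$.

The top class of $F'$ vanishes on the complement of $Z$, where $\varphi$ is a nowhere-zero section. These two open sets cover $S/W$, so the product of the two classes is zero. This contradicts Lemma~\ref{lem:euler}.
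\end{proof}

\section{Failure of the dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda$ from Proposition~\ref{prop:kgraph} and $\mathfrak A=C^*(G)$. The groupoid $\Gg_\Lambda$ is minimal and principal, because its reduction $G$ to an open set meeting every orbit has these properties. The unit of $\mathfrak A$ is finite by Theorem~\ref{thm:finite}.

A tracial state on $\mathfrak A$ would restrict to an invariant probability measure on $X$, so by Proposition~\ref{prop:G} there is none. Every unital stably finite exact $C^*$-algebra has a tracial state \cite{BH,Ha}. Hence the unit of some matrix algebra over $\mathfrak A$ is infinite.
\end{proof}

We close by recording what the construction gives for \'etale groupoids. It shows that the pure infiniteness theorem of \cite{ET} does not extend from the Cantor set to arbitrary compact metrizable unit spaces.

\begin{cor}
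There is a minimal, principal, amenable, second-countable Hausdorff \'etale groupoid $G$, with compact unit space and no invariant probability measure, such that $C^*(G)$ is finite. The groupoid $G$ does not have dynamical comparison, and $C^*(G)$ does not absorb the Jiang--Su algebra.
\end{cor}

\begin{proof}
The first statement has been proved. Either dynamical comparison \cite[Corollary~1.2]{Ma} or Jiang--Su stability \cite{R2} would make the simple traceless nuclear algebra $C^*(G)$ purely infinite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACHMT} B. Armstrong, L.O. Clark, A. an Huef, D. Mart\'inez and I. Tolich, \emph{A dichotomy for inverse-semigroup crossed products via dynamical Cuntz semigroups}, arXiv:2601.07100.

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. \textbf{45} (1982), 297--340.

\bibitem{BL} C. B\"onicke and K. Li, \emph{Ideal structure and pure infiniteness of ample groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 34--63.

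\bibitem{BCFS} J. Brown, L.O. Clark, C. Farthing and A. Sims, \emph{Simplicity of algebras associated to \'etale groupoids}, Semigroup Forum \textbf{88} (2014), 433--452.

\bibitem{Br} L.G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. \textbf{71} (1977), 335--348.

\bibitem{CT} T.M. Carlsen and K. Thomsen, \emph{The structure of the $C^*$-algebra of a locally injective surjection}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 1226--1248.

\bibitem{Cu} J. Cuntz, \emph{The structure of multiplication and addition in simple $C^*$-algebras}, Math. Scand. \textbf{40} (1977), 215--233.

\bibitem{ET} G. Elek and \'A. Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem{ES} D.G. Evans and A. Sims, \emph{When is the Cuntz--Krieger algebra of a higher-rank graph approximately finite-dimensional?}, J. Funct. Anal. \textbf{263} (2012), 183--215.

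\bibitem{GHK} S. Geffen, S. Hua and J. Kranz, \emph{Dynamical comparison for local homeomorphisms}, arXiv:2608.13000.

\bibitem{Ha} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014), 67--92.

\bibitem{Kat} T. Katsura, \emph{A class of $C^*$-algebras generalizing both graph algebras and homeomorphism $C^*$-algebras IV, pure infiniteness}, J. Funct. Anal. \textbf{254} (2008), 1161--1187.

\bibitem{KM} D. Keuppens and D. Mart\'inez, \emph{A groupoid model for R{\o}rdam's finite-infinite $C^*$-algebra}, arXiv:2610.01543.

\bibitem{KPR} A. Kumjian, D. Pask and I. Raeburn, \emph{Cuntz--Krieger algebras of directed graphs}, Pacific J. Math. \textbf{184} (1998), 161--174.

\bibitem{KMP} B.K. Kwa\'sniewski, R. Meyer and A. Prasad, \emph{Type semigroups for twisted groupoids and a dichotomy for groupoid $C^*$-algebras}, arXiv:2502.17190.

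\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000), 1--24.

\bibitem{Ma} X. Ma, \emph{Purely infinite locally compact Hausdorff \'etale groupoids and their $C^*$-algebras}, Int. Math. Res. Not. (2022), 8420--8471.

\bibitem{Mi} J. Milnor, \emph{Construction of universal bundles, II}, Ann. of Math. \textbf{63} (1956), 430--436.

\bibitem{RS} T. Rainone and A. Sims, \emph{A dichotomy for groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 521--563.

\bibitem{RSWY} J. Renault, A. Sims, D.P. Williams and T. Yeend, \emph{Uniqueness theorems for topological higher-rank graph $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{146} (2018), 669--684.

\bibitem{R1} M. R{\o}rdam, \emph{A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

\bibitem{R2} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

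\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory \textbf{17} (1999), 215--264.

\bibitem{V} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\bibitem{Y} T. Yeend, \emph{Groupoid models for the $C^*$-algebras of topological higher-rank graphs}, J. Operator Theory \textbf{57} (2007), 95--120.

\end{thebibliography}

\end{document}
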